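\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Lipschitz source domains]{Sharp regularity for optimal transport maps of Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the potential of the optimal transport map from any bounded Lipschitz domain in $\R^n$ to a convex one is $C^{1,\,1/n}$ up to the boundary and has Hessian in weak $L^{n/(n-1)}$, provided the densities are positive and Dini continuous. Both exponents are sharp.
\end{abstract}
\maketitle

\section{Introduction}
Optimal transport maps onto a convex target are regular in the interior of the source, whatever its shape. Near the boundary of a non-convex source much less is known, because the Monge-Amp\`{e}re measure need not be doubling there and the usual theory of sections breaks down. In this paper we find the optimal global H\"older and Sobolev regularity for Lipschitz source domains, in every dimension.

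Let $n \geq 2$, and let $\Omega_1,\,\Omega_2 \subset \R^n$ be bounded domains, with $\Omega_1$ Lipschitz and $\Omega_2$ convex. Let $f$ and $g$ be probability densities on $\Omega_1$ and $\Omega_2$ that are bounded between positive constants. By \cite{Br} and \cite{C2}, the optimal map from $f$ to $g$ for the quadratic cost is the gradient of a convex function $u$ on $\R^n$ such that
\begin{equation}\label{MA}
g(\nabla u)\det D^2u = f\chi_{\Omega_1}, \qquad \partial u(\R^n) \subset \overline{\Omega_2}.
\end{equation}
We call the densities Dini continuous if they have a concave modulus of continuity $\omega$ with $\int_0^1 t^{-1}\omega(t)\,dt < \infty$. Constant and H\"older densities are examples. We prove:

\begin{thm}\label{Main}
If $f$ and $g$ are Dini continuous, then $u \in C^{1,\,1/n}\left(\overline{\Omega_1}\right) \cap W^{2,\,1}(\Omega_1)$, and
$$[\nabla u]_{C^{1/n}(\overline{\Omega_1})} \leq C, \qquad \left|\{x \in \Omega_1 : |D^2u(x)| > K\}\right| \leq CK^{-\frac{n}{n-1}} \quad \text{for all } K > 0.$$
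In particular, $u \in W^{2,\,p}(\Omega_1)$ for every $p < \frac{n}{n-1}$. The constant $C$ depends only on $n$, the diameters of the domains, the Lipschitz character of $\Omega_1$, the bounds on the densities, and $\omega$.
\end{thm}

Neither conclusion can be improved, even for smooth domains and constant densities. Indeed, the gradient of
\begin{equation}\label{Model}
u(x) = \int_0^{|x|}(s^n-1)_+^{1/n}\,ds
\end{equation}
takes the annulus $B_2 \backslash \overline{B_1}$ to a ball, and $|D^2u|$ is comparable to $(|x|-1)^{1/n-1}$ in the annulus. Thus $\nabla u$ is no better than $C^{1/n}$, and $D^2u \notin L^{n/(n-1)}$. We show in the appendix that the $C^{1,\,1/n}$ estimate can fail for densities that are merely continuous, and that the dependence on the Lipschitz character cannot be dropped.

For rougher densities we have the following result.

\begin{thm}\label{Rough}
Let $\gamma = 1$ if $f$ and $g$ are uniformly continuous, and otherwise let
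$$\gamma = \frac{\inf f\,\inf g}{\sup f\,\sup g}.$$
Then $u \in C^{1,\,\alpha}\left(\overline{\Omega_1}\right) \cap W^{2,\,p}(\Omega_1)$ whenever
$$0 < \alpha < \frac{\gamma}{n+1-\gamma}, \qquad 1 \leq p < \frac{n+1-\gamma}{n+1-2\gamma}.$$
\end{thm}

When $\gamma = 1$ these ranges are $\alpha < 1/n$ and $p < n/(n-1)$. When $\gamma < 1$ we do not claim that they are sharp.

The closest earlier result is due to Mooney and Rakshit \cite{MR}. They proved $C^{1,\,1/2}$ estimates and $W^{2,\,p}$ estimates for $p < 2$ when $n = 2$, the densities are constant, and $\Omega_1$ is a convex domain with finitely many separated, $C^{1,\,1}$, uniformly convex holes. The planar case of (\ref{Model}) is their example. Motivated by the semigeostrophic equations (see \cite{ACDF}), they asked for extensions to higher dimensions and to arbitrary smooth planar domains. Theorem \ref{Main} answers both questions, and it also gives the endpoint bound for the Hessian. For densities bounded between positive constants, Andriyanova and Chen \cite{AC} proved $C^{1,\,\alpha}$ estimates with small $\alpha$ for convex domains with convex holes, and Hu and Li \cite{HL} recently proved $W^{2,\,1+\eps}$ estimates for planar polygons. Theorem \ref{Rough} extends these conclusions to all Lipschitz domains. To our knowledge, even the global H\"older continuity of $\nabla u$ is new for a general smooth source.

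More is true when both domains are convex. Caffarelli established the $C^{1,\,\alpha}$ theory and, for smooth uniformly convex domains, the $C^{2,\,\alpha}$ theory (\cite{C3}, \cite{C4}). The hypotheses of the latter were weakened in \cite{CLW1}, and small non-convex perturbations were treated in \cite{CLW2}. For arbitrary convex domains, $W^{2,\,p}$ estimates for all $p$ were obtained by Savin and Yu \cite{SY} in the plane with constant densities, by Collins and Tong \cite{CT} in all dimensions with Dini densities, and by Chen, Li and Wang \cite{CLiW} with continuous densities. For interior Sobolev estimates we refer to \cite{C1}, \cite{DF}, \cite{DFS}, \cite{Sch}, and in the plane also to \cite{LYYZ}.

Our proof does not use sections. The H\"older estimate is suggested by a short computation. If $u > 0$ is a smooth convex solution of $\det D^2u = \rho > 0$, then at a critical point of $G = \log(u_e^{n+1}/u)$ with $u_e > 0$ we have
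$$u^{ij}G_{ij} = (n+1)\frac{\rho_e}{\rho\,u_e}.$$
One thus expects $u^{n/(n+1)}$ to grow at most linearly in the directions in which $\rho$ is nondecreasing, whatever supporting plane has been subtracted from $u$. Near each point, the characteristic function of a Lipschitz domain is nondecreasing in a cone of directions, and for a convex function a cone of directions controls all the others. We turn this into a proof by means of a two-point maximum principle with a convex weight.

For the Hessian estimate we compare $u$ with the smallest function $u^K \geq u$ whose second derivative in a fixed direction $e$ is at most $K$. The H\"older estimate shows that near $\Omega_1$ the set $\{u^K > u\}$ consists of segments of length at most $CK^{-n/(n-1)}$. Since the gradient of $u^K$ also takes values in $\overline{\Omega_2}$, conservation of mass forces $u_{ee}$ to be comparable to $K$, on average, at the endpoints of these segments. This makes the segments shrink quickly as $K$ grows. The only error comes from the segments that reach $\partial\Omega_1$, and it has exactly the size claimed in Theorem \ref{Main}.

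The first argument uses the doubling of variables with a concave modulus introduced by Ishii and Lions \cite{IL}. Maximum principles for increments of transport potentials go back to Caffarelli \cite{C5}; see also Kolesnikov \cite{K}. The second argument borrows from the study of convex envelopes in \cite{ALL} and from the method of sliding paraboloids (\cite{S}, \cite{M}).

Section \ref{Preliminaries} fixes notation and lists some elementary facts. Section \ref{KeyLemmas} contains the two-point estimate and two lemmas about $u^K$, and in Section \ref{ProofMain} we deduce Theorems \ref{Main} and \ref{Rough} from them. Section \ref{FutureDirections} lists some open problems. The appendix, Section \ref{Appendix}, contains the proofs of the elementary facts and the counterexamples.

\section{Preliminaries}\label{Preliminaries}

After translating the domains, we may fix $\delta \in (0,\,1)$ such that
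$$\Omega_1 \subset B_{1/\delta}, \qquad B_{\delta} \subset \Omega_2 \subset B_{1/\delta}, \qquad \delta \leq f,\,g \leq \delta^{-1},$$
and such that for each $x_0 \in \partial\Omega_1$ the set $\Omega_1 \cap B_{\delta}(x_0)$ is, after a rotation, the part of $B_{\delta}(x_0)$ above the graph of a $\delta^{-1}$-Lipschitz function. Constants that depend only on $n$ and $\delta$ are called universal. For some universal $C$ and all $t > 0$ we have
\begin{equation}\label{Layer}
|\{x \in \Omega_1 : \dist(x,\,\partial\Omega_1) \leq t\}| \leq Ct.
\end{equation}
Until the last step of Section \ref{ProofMain} we assume that $f$ and $g$ are restrictions of smooth positive functions on $\R^n$. No estimate will depend on this smoothness.

Let $v$ be the convex function on $\Omega_2$ whose gradient pushes $g$ forward to $f$, normalized by $\inf v = 0$. It is $\delta^{-1}$-Lipschitz, so it extends continuously to $\overline{\Omega_2}$. The potential in (\ref{MA}) is
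$$u = \max_{p \in \overline{\Omega_2}} \ell_p, \qquad \ell_p(x) := p \cdot x - v(p).$$
The supporting planes of $u$ are among the $\ell_p$, and
\begin{equation}\label{Growth}
u(0) = 0, \qquad |\nabla u| \leq \delta^{-1}, \qquad u(x) \geq \delta|x| - 2\delta^{-2}.
\end{equation}
If $v$ is differentiable at $p \in \Omega_2$, then $p \in \partial u(E)$ exactly when $\nabla v(p) \in E$. Hence $\int_{\partial u(E)}g = \int_{E \cap \Omega_1}f$ for Borel sets $E$.

We use Caffarelli's interior regularity theorem (\cite{C2}, see also \cite[Theorem 3.3]{DF2}): if the source is open and bounded, the target is bounded and convex, and the densities are smooth and bounded between positive constants, then $u$ is smooth in the source. Thus $u \in C^{\infty}(\Omega_1)$, and in the Alexandrov sense on $\R^n$ we have
\begin{equation}\label{Feq}
\det D^2u = F\chi_{\Omega_1}, \qquad F := f/g(\nabla u).
\end{equation}
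We also use that a convex function $w$ on $\R^n$ has a second order Taylor expansion almost everywhere, and that if $\partial w(\R^n) \subset \overline{\Omega_2}$, then its pointwise Hessian satisfies (see \cite[Section 4]{Mc})
\begin{equation}\label{AreaIneq}
\int_{\R^n} g(\nabla w)\det D^2w\,dx \leq \int_{\Omega_2}g = 1.
\end{equation}

The next four lemmas are proved in the appendix. The first is the viscosity form of (\ref{Feq}).

\begin{lem}\label{Viscosity}
If a $C^2$ function $\varphi$ touches $u$ from below at $x$ and $D^2\varphi(x) > 0$, then $x \in \overline{\Omega_1}$ and $\det D^2\varphi(x) \leq \limsup_{\Omega_1 \ni y \to x}F(y)$.
\end{lem}

Apart from (\ref{Layer}), the Lipschitz property of $\Omega_1$ enters only through the second.

\begin{lem}\label{Directions}
There are finitely many unit vectors $e_j$ and smooth functions $\zeta_j : \R^n \to [0,\,1]$, and a universal $r \in (0,\,1)$, with the following properties. The $\zeta_j$ are universally bounded in $C^2$ and are constant outside $B_{2/\delta}$, and:
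\begin{enumerate}
\item[(a)] If $x \in \overline{\Omega_1}$ and $\zeta_j(x) > 0$, then $x + he_j \in \Omega_1$ for $0 < h \leq r$.
\item[(b)] For each $x \in \R^n$ there is a set $J(x)$ of $n$ indices such that $\zeta_i = 1$ in $B_r(x)$ for $i \in J(x)$, and the convex hull of $\{\pm e_i : i \in J(x)\}$ contains $\overline{B_r}$.
\end{enumerate}
\end{lem}

The third passes from these directions to arbitrary ones. We put $C_1 = 2/r$.

\begin{lem}\label{AllDirections}
Let $x \in \R^n$, let $0 < \rho \leq r$, and let $m$ be a function on $(0,\,\infty)$. Assume that
$$(u - \ell_q)(y + he_i) \leq m(h) \quad \text{for all } y \in B_{\rho}(x),\ q \in \partial u(y),\ i \in J(x),\ h > 0.$$
Then
$$(u - \ell_q)(y + z) \leq m(C_1|z|) \quad \text{for all } y \in B_{\rho/2}(x),\ q \in \partial u(y),\ 0 < C_1|z| \leq \rho.$$
\end{lem}

For a symmetric matrix $A$ we write $A[z] = Az \cdot z$. If $A > 0$ and a unit vector $e$ is given, we let $\hat{A}[z] = \min_{t \in \R}A[z + te]$.

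\begin{lem}\label{Matrix}
Let $A_1,\,A_2 > 0$, $\vartheta \in [0,\,1]$ and $\lambda,\,K > 0$, and let $H$ be a hyperplane through $0$ that does not contain $e$. If $N$ is symmetric and
$$N[z + te] \geq \lambda\left(\vartheta\hat{A}_1[z] + (1-\vartheta)\hat{A}_2[z]\right) + Kt^2 \quad \text{for all } z \in H,\ t \in \R,$$
then
$$\det N \geq \lambda^{n-1}K\left(\frac{\det A_1}{A_1[e]}\right)^{\vartheta}\left(\frac{\det A_2}{A_2[e]}\right)^{1-\vartheta}.$$
\end{lem}

\section{Key Lemmas}\label{KeyLemmas}

The first lemma converts control of the oscillation of $F$ into a modulus of continuity for $\nabla u$. Throughout we set
$$k = 1 + \frac{1}{n}, \qquad L = \frac{2}{\delta}.$$

\begin{lem}\label{TwoPoint}
Let $\sigma \in (0,\,1)$, and let $\kappa$ be a nondecreasing $C^1$ function on $(0,\,\infty)$ with $0 < \inf\kappa \leq \sup\kappa \leq 1-\sigma$. Assume that
\begin{equation}\label{Hyp}
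F(x') \geq \left(1 - \kappa(s) + \sigma\sqrt{s}\right)F(x)
\end{equation}
whenever $x,\,x' \in \Omega_1$, $0 < s \leq 1$ and $|x - x'| \leq \sigma s$. Define
$$\psi(s) = L\exp\left(\int_1^s\frac{n+1}{n+\kappa(t)}\,\frac{dt}{t}\right).$$
Then $u$ is differentiable in $B_{2/\delta}$, and
$$|\nabla u(x) - \nabla u(y)| \leq C\,\frac{\psi(|x-y|)}{|x-y|} \quad \text{for distinct } x,\,y \in B_{2/\delta},$$
where $C$ depends only on $n$, $\delta$ and $\sigma$.
\end{lem}

\begin{proof}
In this proof $C$ and $c$ denote positive constants that depend only on $n$, $\delta$ and $\sigma$. Let $\phi = \psi^{1/k}$. Since $s\phi'/\phi = n/(n+\kappa)$ and $\kappa' \geq 0$, we have
\begin{equation}\label{phi}
\frac{1}{k} < \frac{s\phi'}{\phi} < 1, \qquad -n\phi\phi'' \geq \kappa\phi'^2, \qquad 1 + \frac{\sigma}{n+1} \leq \frac{s\psi'}{\psi} \leq k.
\end{equation}
In particular $\psi(s)/s$ is increasing and $\phi(s)/s$ is decreasing. The latter tends to infinity as $s \to 0$, because $\inf\kappa > 0$. Taking $x = x'$ in (\ref{Hyp}) gives
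\begin{equation}\label{kappa}
\kappa(s) \geq \sigma\sqrt{s} \quad \text{for } s \leq 1.
\end{equation}

\medskip
\noindent{\bf Step 1: The two-point inequality.} Let $\langle x\rangle = (1+|x|^2)^{1/2}$. Choose $M_1$ such that
\begin{equation}\label{M1}
36\,C_1^2\exp\left(-\frac{\sigma M_1}{n+1}\right) < 1.
\end{equation}
Then choose $M_2 > 0$ such that $M_2\langle x\rangle + M_1\zeta_j$ has positive definite Hessian on $\R^n$ for each $j$, and put $M_3 = (M_2+1)/\delta$. For $\theta > 0$, $p \in \overline{\Omega_2}$ and a fixed $\eps \in (0,\,1)$ we define
$$w_p = u - \ell_p + \eps, \qquad \eta_{j,p}(x) = \theta\exp\left(M_2\langle x\rangle - M_3\ell_p(x) - M_1(1-\zeta_j(x))\right).$$
The function $w_p$ is $L$-Lipschitz, and $w_p \geq \eps$. By the choice of the constants and (\ref{Growth}),
\begin{equation}\label{eta}
D^2\eta_{j,p} > 0, \qquad |\nabla\eta_{j,p}| \leq C\eta_{j,p}, \qquad \eta_{j,p}(x) \leq C\theta\exp(-|x|) \ \text{ if } w_p(x) \leq 1.
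\end{equation}
We claim that for some $\theta_0 > 0$ depending only on $n$, $\delta$ and $\sigma$, the inequality
\begin{equation}\label{Key}
w_p\left(x + s\eta_{j,p}(x)e_j\right)^{1/k} \leq w_p(x)^{1/k} + \eta_{j,p}(x)^{1/k}\phi(s)
\end{equation}
holds for all $\theta \leq \theta_0$, all $j$ and $p$, all $s > 0$, and all $x$ with $w_p(x) \leq 1$.

Consider the set of such $(\theta,\,j,\,p,\,x,\,s)$ for which the left side of (\ref{Key}) is greater than or equal to the right side. On this set the Lipschitz bound for $w_p$ gives $\psi(s) \leq Ls$, that is, $s \leq 1$. Since $w_p^{1/k}$ is Lipschitz with a constant depending on $\eps$, we also have there
$$\phi(1) \leq \frac{\phi(s)}{s} \leq C_{\eps}\left(\theta\exp(-|x|)\right)^{\frac{1}{n+1}}.$$
Hence $\theta$ and $s$ stay away from $0$, $x$ stays bounded, and the set is compact. If the claim is false, the set is nonempty, and we choose an element with the smallest $\theta$. By continuity, for this $\theta$ the inequality (\ref{Key}) always holds, and it is an equality at the chosen $(j,\,p,\,x,\,s)$.

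We write $e = e_j$, $w = w_p$, $\eta = \eta_{j,p}$, and
$$x' = x + s\eta(x)e, \qquad U = \left(\frac{w(x)}{\eta(x)}\right)^{1/k}, \qquad V = \left(\frac{w(x')}{\eta(x)}\right)^{1/k} = U + \phi(s).$$
When no argument is shown, $\eta$ is evaluated at $x$, and $\phi$ and $\kappa$ at $s$.

The convex function $t \mapsto w(x + t\eta e)$ is touched from above at $t = s$ by $\eta(U + \phi(t))^k$. It is therefore differentiable at $s$, and
\begin{equation}\label{First}
w_e(x') = kV^{1/n}\phi'.
\end{equation}
The second derivative of the upper function at $s$ must be nonnegative. By (\ref{phi}) it is at most $\frac{k}{n}\eta V^{1/n-1}\phi'^2(1 - \kappa V/\phi)$, so $\kappa V \leq \phi$. Since $V \geq \phi$, we also get
\begin{equation}\label{Second}
\eta\,w_{ee}(x') \leq \frac{k}{n}V^{1/n-1}\phi'^2(1-\kappa) \qquad \text{if } x' \in \Omega_1.
\end{equation}
Combining $\kappa V \leq \phi$ with (\ref{phi}), (\ref{kappa}) and $\phi(s) \leq \phi(1)\sqrt{s}$, we obtain
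\begin{equation}\label{Small}
\frac{V}{k\phi'} \leq \frac{\sqrt{s}}{\sigma}, \qquad w(x) \leq w(x') \leq C\eta \leq C\theta_0.
\end{equation}
We take $\theta_0$ small enough that $w(x) < 1$ and $\eta < \min\{r,\,\sigma\}$.

\medskip
\noindent{\bf Step 2: We have $\zeta_j(x) > 0$.} Suppose that $\zeta_j(x) = 0$, and let $\bar{\eta} = \exp(M_1)\eta$. For $y \in B_r(x)$, $q \in \partial u(y)$ and $i \in J(x)$ we have $w_q(y) = \eps$ and
$$\eta_{i,q}(y) = \theta\exp\left(M_2\langle y\rangle - M_3u(y)\right) \geq \bar{\eta}\exp\left(-C|y-x| - M_3w(x)\right).$$
By (\ref{Small}), if $\theta_0$ is small then $\eta_{i,q}(y) \geq \bar{\eta}/2$ for $y \in B_{\rho}(x)$, where $\rho \leq r$ depends only on $n$, $\delta$ and $\sigma$. We apply (\ref{Key}) at $(i,\,q,\,y)$. Since $(a+b)^k \leq 2(a^k + b^k)$ and $\tau \mapsto \tau\psi(h/\tau)$ is decreasing, we get
$$(u - \ell_q)(y + he_i) \leq \eps + \bar{\eta}\,\psi(2h/\bar{\eta}) \quad \text{for all } h > 0.$$
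Now let
$$t = \frac{2w(x')}{w_e(x')} = \frac{2\eta V}{k\phi'}.$$
By (\ref{Small}), $t$ and $|x'-x|$ are at most $C\theta_0$. So for $\theta_0$ small, Lemma \ref{AllDirections} applies with $y = x'$ and $z = -te$. It gives, for $q \in \partial u(x')$,
\begin{align*}
\eps \leq w(x' - te) &= w(x') - tw_e(x') + (u - \ell_q)(x' - te) \\
&\leq -w(x') + \eps + \bar{\eta}\,\psi(2C_1t/\bar{\eta}).
\end{align*}
By concavity, $\phi(t/\eta) \leq \phi(s) + \phi'(s)t/\eta \leq 3V$. Using the lower bound for $s\psi'/\psi$ in (\ref{phi}), we conclude that
$$\eta V^k = w(x') \leq \bar{\eta}\left(\frac{2C_1\eta}{\bar{\eta}}\right)^{1+\frac{\sigma}{n+1}}(3V)^k \leq 36\,C_1^2\exp\left(-\frac{\sigma M_1}{n+1}\right)\eta V^k.$$
This contradicts (\ref{M1}).

\medskip
\noindent{\bf Step 3: A test function at $x$.} If $x \in \overline{\Omega_1}$, then $x' \in \Omega_1$ by Step 2 and Lemma \ref{Directions}(a), and we let $\tilde{w} = w$. Otherwise we let $\tilde{w}$ be a supporting affine function of $w$ at $x'$. In both cases $\tilde{w}$ is convex and smooth near $x'$, and it touches $w$ from below there. By (\ref{First}) and the implicit function theorem, there is a smooth function $h$ near $x$ such that
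\begin{equation}\label{Implicit}
\tilde{w}(y + h(y)e) = V^k\eta(y), \qquad h(x) = s\eta(x).
\end{equation}
Let $S = h/\eta$ and $Q(t) = (V - \phi(t))^k$. Applying (\ref{Key}) at the points $y$ near $x$, with $S(y)$ in place of $s$, we see that
$$\varphi(y) := \eta(y)\,Q(S(y))$$
touches $w$ from below at $x$. At $x$ we have
$$D^2\varphi = Q'D^2h + (Q - sQ')D^2\eta + \eta Q''\,\nabla S \otimes \nabla S,$$
where
$$Q = U^k, \qquad Q' = -kU^{1/n}\phi', \qquad Q'' \geq \frac{k}{n}U^{1/n-1}\phi'^2.$$
Let $A = D^2\tilde{w}(x')$. Differentiating (\ref{Implicit}) gives
$$w_e(x')(1 + h_e) = V^k\eta_e, \qquad w_e(x')D^2h[z] + A[z + (\nabla h \cdot z)e] = V^kD^2\eta[z].$$
We substitute these identities and (\ref{First}) in the formula for $D^2\varphi$. With $\lambda = (U/V)^{1/n}$, the result is
\begin{equation}\label{Hessphi}
D^2\varphi[z] = \lambda A[z + (\nabla h \cdot z)e] + U^{1/n}(ks\phi' - \phi)D^2\eta[z] + \eta Q''(\nabla S \cdot z)^2,
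\end{equation}
and
$$\eta S_e = -(1 + E), \qquad E := \eta_e\left(s - \frac{V}{k\phi'}\right).$$
By (\ref{eta}) and (\ref{Small}) we have $|E| \leq C\theta_0\sqrt{s} \leq \sigma\sqrt{s}/4$ if $\theta_0$ is small.

The middle term in (\ref{Hessphi}) is positive definite by (\ref{phi}) and (\ref{eta}), and the other two are nonnegative. Lemma \ref{Viscosity} thus shows that $x \in \overline{\Omega_1}$. Hence $A = D^2u(x')$ and $\det A = F(x')$. For $z \perp \nabla S$ and $t \in \R$, (\ref{Hessphi}) gives
$$D^2\varphi[z + te] \geq \lambda\hat{A}[z] + \frac{k}{n\eta}U^{1/n-1}\phi'^2(1+E)^2\,t^2.$$
We apply Lemma \ref{Matrix} and (\ref{Second}). The powers of $U$ and $V$ cancel, because $\lambda^{n-1}U^{1/n-1} = V^{1/n-1}$, and we are left with
$$\det D^2\varphi(x) \geq \frac{(1+E)^2}{1-\kappa}F(x') \geq \frac{1 - \sigma\sqrt{s}/2}{1-\kappa}F(x').$$
On the other hand, $|x - x'| < \sigma s$, so Lemma \ref{Viscosity} and (\ref{Hyp}) give
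$$\det D^2\varphi(x) \leq \frac{F(x')}{1 - \kappa + \sigma\sqrt{s}}.$$
These two inequalities are incompatible, since by (\ref{kappa})
$$\left(1 - \sigma\sqrt{s}/2\right)\left(1 - \kappa + \sigma\sqrt{s}\right) \geq 1 - \kappa + \sigma\sqrt{s}/2.$$
This proves the claim.

\medskip
\noindent{\bf Step 4: Conclusion.} We use (\ref{Key}) with $\theta = \theta_0$ at a point $y \in B_{3/\delta}$, with slope $q \in \partial u(y)$, and let $\eps \to 0$. Since $\eta_{j,q}(y) \geq c$, we obtain $(u - \ell_q)(y + he_j) \leq C\psi(h)$ for all $j$ and all $h > 0$. Lemma \ref{AllDirections} for small $z$, and the Lipschitz bound for the remaining $z$, now give
$$0 \leq (u - \ell_q)(y + z) \leq C\psi(|z|) \quad \text{for } y \in B_{2/\delta},\ q \in \partial u(y),\ z \neq 0.$$
As $\psi(s) = o(s)$, the function $u$ is differentiable at $y$. If $x \in B_{2/\delta}$ and $h = |x-y|$, then the convex function $u - \ell_{\nabla u(y)}$ lies between $0$ and $C\psi(2h)$ in $B_h(x)$. Its gradient at $x$ is therefore bounded by $C\psi(h)/h$.
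\end{proof}

The other two lemmas concern a one-directional envelope of $u$. Fix a unit vector $e$, and for $K > 0$ define
\begin{equation}\label{Envelope}
u^K(x) = \sup_{a,\,b > 0}\left\{\frac{b\,u(x - ae) + a\,u(x + be)}{a+b} - \frac{K}{2}ab\right\}.
\end{equation}
The Lipschitz bound gives $u \leq u^K \leq u + C/K$. Each function in the supremum is convex in $x$, and its gradient lies in $\overline{\Omega_2}$ because $\Omega_2$ is convex. Hence $u^K$ is convex and $\partial u^K(\R^n) \subset \overline{\Omega_2}$. On each line parallel to $e$, the function $u^K - \frac{K}{2}(x \cdot e)^2$ is the concave envelope of $u - \frac{K}{2}(x \cdot e)^2$.

Let $E_K = \{u^K > u\}$. These sets are open, and they decrease as $K$ grows. A point $x \in E_K$ lies in a maximal open segment of $E_K$ parallel to $e$. This segment is bounded, and we denote it by
$$I = (x_-,\,x_+), \qquad x_- = x - ae, \qquad x_+ = x + be.$$
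On $I$ the function $u^K$ agrees with a parabola with second derivative $K$, which lies above $u$ on the whole line and touches it at $x_{\pm}$. In particular the supremum in (\ref{Envelope}) is attained at these $a$ and $b$, and
\begin{equation}\label{Jump}
u_e(x_+) - u_e(x_-) = K|I|.
\end{equation}
We let $G_K$ be the union of those segments $I$ whose closure lies in $\Omega_1$. For $x \in G_K$ we put
$$\vartheta = \frac{a}{a+b}, \qquad \tau_{\pm} = \frac{u_{ee}(x_{\pm})}{K} \in (0,\,1], \qquad \tau = \vartheta\tau_+ + (1-\vartheta)\tau_-.$$
Since $a$ and $b$ are lower semicontinuous in $(x,\,K)$, all of these objects are Borel in $(x,\,K)$.

The next lemma shows that $\tau$ cannot be small on average.

\begin{lem}\label{Mass}
For almost every $x \in G_K$ we have
$$\nabla u^K(x) = \vartheta\nabla u(x_+) + (1-\vartheta)\nabla u(x_-), \qquad \det D^2u^K(x) \geq \frac{\min\{F(x_+),\,F(x_-)\}}{\tau}.$$
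Moreover,
$$\int_{G_K}g(\nabla u^K)\det D^2u^K \leq \int_{E_K \cap \Omega_1}f.$$
\end{lem}

\begin{proof}
Let $x \in G_K$ be a point where $u^K$ has a second order expansion. For small $z \in \R^n$ and $t \in \R$, we use $(a+t,\,b-t)$ in the definition of $u^K(x+z+te)$ to get
$$u^K(x+z+te) \geq \frac{(b-t)\,u(x_- + z) + (a+t)\,u(x_+ + z)}{a+b} - \frac{K}{2}(a+t)(b-t).$$
Equality holds at $(z,\,t) = (0,\,0)$. The first order terms give the formula for $\nabla u^K(x)$. The second order terms give
$$D^2u^K(x)[z+te] \geq \vartheta D^2u(x_+)[z] + (1-\vartheta)D^2u(x_-)[z] + 2t\,P \cdot z + Kt^2,$$
where $P = (\nabla u(x_+) - \nabla u(x_-))/|I|$. By (\ref{Jump}), $P \cdot e = K \neq 0$. So Lemma \ref{Matrix} applies with $H = P^{\perp}$, and
$$\det D^2u^K(x) \geq \left(\frac{F(x_+)}{\tau_+}\right)^{\vartheta}\left(\frac{F(x_-)}{\tau_-}\right)^{1-\vartheta}.$$
The second assertion follows because $\tau_+^{\vartheta}\tau_-^{1-\vartheta} \leq \tau$.

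At points of $\Omega_1 \backslash E_K$ the function $u^K$ touches $u$ from above, so $g(\nabla u^K)\det D^2u^K \geq f$ almost everywhere in this set. Subtracting the integral over this set from (\ref{AreaIneq}) proves the last assertion.
\end{proof}

The final lemma shows that $E_K$ shrinks quickly when $\tau$ is not small.

\begin{lem}\label{Speed}
Let $\mu$ be a positive continuous function on $\overline{\Omega_1}$, and let $m(K) = \int_{E_K \cap \Omega_1}\mu$. Then for almost every $K$,
$$-Km'(K) \geq \int_{G_K}\frac{\min\{\mu(x_+),\,\mu(x_-)\}}{1-\tau}\,dx.$$
\end{lem}

\begin{proof}
For $x \in \Omega_1$ let
$$\Theta(x) = \sup_{t \neq 0}\,\frac{2}{t^2}\left(u(x+te) - u(x) - tu_e(x)\right),$$
so that $E_K \cap \Omega_1 = \{\Theta > K\}$. The functions in this supremum are locally Lipschitz in $x$, uniformly in $t$. For small $t$ this follows from the smoothness of $u$ in $\Omega_1$, and for the other $t$ from the Lipschitz bounds for $u$ and, locally, for $u_e$. Thus $\Theta$ is locally Lipschitz.

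Fix a line $l$ parallel to $e$. By the one-dimensional area formula, for almost every $K$ the derivative $\Theta_e$ exists and is nonzero at every point of $l \cap \{\Theta = K\}$. The same formula gives, for $K_1 < K_2$,
\begin{equation}\label{Coarea}
\int_{l \cap \{K_1 < \Theta \leq K_2\}}\mu \geq \int_{K_1}^{K_2}\sum_{l \cap \{\Theta = K\}}\frac{\mu}{|\Theta_e|}\,dK.
\end{equation}
Take such a $K$, and let $I = (x_-,\,x_+)$ be a segment of $G_K$ in $l$. For $y \in l$ near $x_+$ we have
$$\Theta(y) \geq \frac{2}{|y-x_-|^2}\left(u(x_-) - u(y) + |y-x_-|\,u_e(y)\right),$$
and both sides equal $K$ at $y = x_+$. Their derivatives therefore agree at $x_+$. Together with the same argument at $x_-$, this shows that
$$\Theta(x_{\pm}) = K, \qquad \Theta_e(x_{\pm}) = \mp\frac{2K(1-\tau_{\pm})}{|I|}.$$
In view of these signs, distinct segments have no endpoint in common. The sum in (\ref{Coarea}) is thus at least
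\begin{align*}
\sum_I\frac{|I|}{2K}\left(\frac{\mu(x_+)}{1-\tau_+} + \frac{\mu(x_-)}{1-\tau_-}\right) &= \frac{1}{K}\int_{l \cap G_K}\left(\frac{\vartheta\,\mu(x_+)}{1-\tau_+} + \frac{(1-\vartheta)\,\mu(x_-)}{1-\tau_-}\right) \\
&\geq \frac{1}{K}\int_{l \cap G_K}\frac{\min\{\mu(x_+),\,\mu(x_-)\}}{1-\tau},
\end{align*}
where we used the convexity of $t \mapsto (1-t)^{-1}$. Integrating (\ref{Coarea}) over all the lines gives
$$m(K_1) - m(K_2) \geq \int_{K_1}^{K_2}\frac{1}{K}\int_{G_K}\frac{\min\{\mu(x_+),\,\mu(x_-)\}}{1-\tau}\,dx\,dK,$$
and the lemma follows by differentiation.
\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{Rough}}\label{ProofMain}

\begin{proof}[{\bf Proof of Theorems \ref{Main} and \ref{Rough}}]
There are three cases:
\begin{enumerate}
\item[(i)] $\inf f\,\inf g \geq \gamma\sup f\,\sup g$ for some $\gamma < 1$, and $0 < \alpha < \gamma/(n+1-\gamma)$.
\item[(ii)] $f$ and $g$ have a concave modulus of continuity $\omega$, and $0 < \alpha < 1/n$.
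\item[(iii)] In addition $\omega$ satisfies the Dini condition, and $\alpha = 1/n$.
\end{enumerate}
In each case we will show, with $\beta = 1/(1-\alpha)$, that
\begin{equation}\label{Goal}
[\nabla u]_{C^{\alpha}(B_{2/\delta})} \leq C, \qquad \left|\{x \in \Omega_1 : |D^2u| > K\}\right| \leq CK^{-\beta}.
\end{equation}
Here $C$ depends only on $n$, $\delta$, $\alpha$, and either $\gamma$ or $\omega$. This implies both theorems. In Steps 1 and 2 the densities are smooth.

\medskip
\noindent{\bf Step 1: The H\"older estimate.} In cases (i) and (ii) we apply Lemma \ref{TwoPoint} with the constant function
$$\kappa = \frac{1-n\alpha}{1+\alpha} \in (0,\,1), \qquad \text{for which } \psi(s) = Ls^{1+\alpha}.$$
In case (i) we have $F(x') \geq \gamma F(x)$ for all $x,\,x' \in \Omega_1$, and the restriction on $\alpha$ says that $\kappa > 1-\gamma$. So (\ref{Hyp}) holds with $\sigma = \min\{1-\kappa,\,\kappa-1+\gamma\}$, and the estimate follows.

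Case (i) always applies with $\gamma = \delta^4$. Hence $\nabla u$ is universally bounded in $C^{\alpha_0}(B_{2/\delta})$ for some universal $\alpha_0 > 0$. In cases (ii) and (iii) it follows that
$$F(x') \geq \left(1 - \bar{\omega}(|x-x'|)\right)F(x), \qquad \bar{\omega}(t) := C\omega(Ct^{\alpha_0}),$$
for $x,\,x' \in \Omega_1$ with $|x-x'| \leq 1$. In case (ii) we then obtain (\ref{Hyp}) by choosing $\sigma$ so small that $\bar{\omega}(\sigma) + \sigma \leq \kappa \leq 1-\sigma$.

In case (iii) the modulus $\bar{\omega}$ also satisfies the Dini condition. Choose $\sigma$ such that $\bar{\omega}(\sigma) + \sigma \leq 1/4$. Let $\kappa_0(t) = \bar{\omega}(\sigma t) + \sigma\sqrt{t}$ for $t \leq 1$, and extend it as a constant for $t \geq 1$. For $\nu \in (0,\,1/4)$, the function
$$\kappa(s) = \nu + \frac{1}{s}\int_s^{2s}\kappa_0(t)\,dt$$
satisfies the hypotheses of Lemma \ref{TwoPoint}. Since $\frac{n+1}{n+\kappa} \geq k - \kappa$, for $s \leq 1$ we have
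$$\psi(s) \leq Ls^k\exp\left(\int_s^1\frac{\kappa(t)}{t}\,dt\right) \leq Cs^{k-\nu}.$$
Neither this constant nor the one in Lemma \ref{TwoPoint} depends on $\nu$. Letting $\nu \to 0$ gives the $C^{1/n}$ estimate for $\nabla u$.

\medskip
\noindent{\bf Step 2: The Hessian estimate.} Fix a unit vector $e$, and let $K \geq 2/\delta$. By (\ref{Jump}) and (\ref{Growth}), the segments $I$ of $E_K$ have length at most $1$, so those that meet $\Omega_1$ have closure in $B_{2/\delta}$. For these, (\ref{Jump}) and Step 1 give $K|I| \leq C|I|^{\alpha}$, that is,
\begin{equation}\label{Length}
|I| \leq CK^{-\beta}.
\end{equation}
A point of $(E_K \cap \Omega_1) \backslash G_K$ lies on a segment whose closure meets $\partial\Omega_1$. By (\ref{Layer}) and (\ref{Length}),
\begin{equation}\label{Error}
|(E_K \cap \Omega_1) \backslash G_K| \leq CK^{-\beta}.
\end{equation}

In case (i) we let $\mu$ be the constant $\sup f$, and we put $\gamma' = 1$. In cases (ii) and (iii) we let $\mu = f$, and we put $\gamma = \gamma' = 3/4$. We claim that for $K \geq K_0$ and almost every $x \in G_K$,
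\begin{equation}\label{Compare}
g(\nabla u^K(x))\,F(x_{\pm}) \geq \gamma\mu(x), \qquad \mu(x_{\pm}) \geq \gamma'\mu(x),
\end{equation}
where $K_0$ has the same dependence as $C$. In case (i) this is immediate. In the other cases it follows from the continuity of $f$ and $g$. Indeed, $|x - x_{\pm}| \leq CK^{-\beta}$ by (\ref{Length}), and $|\nabla u^K(x) - \nabla u(x_{\pm})| \leq CK^{-\alpha\beta}$ by Lemma \ref{Mass} and Step 1.

Let $m(K) = \int_{E_K \cap \Omega_1}\mu$. Since $f \leq \mu$, Lemmas \ref{Mass} and \ref{Speed} and (\ref{Compare}) give, for almost every $K \geq K_0$,
$$\gamma\int_{G_K}\frac{\mu}{\tau} \leq m(K), \qquad \gamma'\int_{G_K}\frac{\mu}{1-\tau} \leq -Km'(K).$$
By the Cauchy-Schwarz inequality,
$$1 \leq \frac{\gamma^2}{\tau} + \frac{(1-\gamma)^2}{1-\tau}.$$
We multiply by $\mu$, integrate over $G_K$, and use (\ref{Error}) to get
$$m - CK^{-\beta} \leq \gamma m - \frac{(1-\gamma)^2}{\gamma'}Km'.$$
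Equivalently,
$$(K^qm)' \leq CK^{q-\beta-1}, \qquad q := \frac{\gamma'}{1-\gamma}.$$
We have $q > \beta$: in case (i) because $\alpha < \gamma$, and in the other cases because $q = 3$ and $\beta \leq 2$. As $m$ is nonincreasing, the singular part of its derivative is nonpositive, and we may integrate from $K_0$ to $K$. We conclude that
$$m(K) \leq CK^{-\beta} \quad \text{for } K \geq K_0.$$
Now $E_K$ contains $\{x \in \Omega_1 : u_{ee} > K\}$, and $|D^2u| \leq \Delta u$ by convexity. Summing over the coordinate directions gives the second estimate in (\ref{Goal}) for large $K$. For bounded $K$ it is trivial.

\medskip
\noindent{\bf Step 3: Approximation.} Given general densities, we extend them to $\R^n$ with the same bounds and, in cases (ii) and (iii), the same modulus of continuity. We then mollify them and multiply by constants tending to $1$ to restore unit mass. The resulting smooth densities $f_i,\,g_i$ converge to $f,\,g$ in $L^1$. For large $i$ they satisfy our hypotheses with $\delta/2$ in place of $\delta$, and with the same $\gamma$ or with $2\omega$ in place of $\omega$.

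The dual potentials $v_i$ are uniformly Lipschitz, and the gradient of any limit pushes $g$ forward to $f$. By uniqueness $v_i \to v$ uniformly, and hence $u_i \to u$ uniformly. The H\"older estimate passes to the limit. Since $\beta > 1$, the Hessians $D^2u_i$ converge weakly to $D^2u$ in $L^p(\Omega_1)$ for $1 < p < \beta$. Up to constants, the second estimate in (\ref{Goal}) is equivalent to
$$\int_E|D^2u| \leq C|E|^{1-1/\beta} \quad \text{for all Borel sets } E \subset \Omega_1,$$
and this is preserved under weak limits.
\end{proof}

\section{Future Directions}\label{FutureDirections}

We mention three problems that our arguments leave open.

\begin{enumerate}
\item In the setting of \cite{MR}, the proof given there yields the pointwise bound $|D^2u| \leq C\dist(\cdot,\,\partial\Omega_1)^{-1/2}$ near the holes. Our Hessian estimate is a bound in measure. Decide whether $|D^2u| \leq C\dist(\cdot,\,\partial\Omega_1)^{1/n-1}$ for all smooth domains and densities.

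\item Find the best exponents in Theorem \ref{Rough} when $\gamma < 1$. By the examples in \cite{W}, they must degenerate as $\gamma \to 0$.

\item Determine the regularity for source domains that are less than Lipschitz, for instance those bounded by H\"older graphs. This may matter for the semigeostrophic equations, where the source moves with the flow.
\end{enumerate}

\section{Appendix}\label{Appendix}

We first prove the lemmas of Section \ref{Preliminaries}.

\begin{proof}[Proof of Lemma \ref{Viscosity}]
For small $\eps$ and $\rho$, the function $\tilde{\varphi}(y) = \varphi(y) + \eps(\rho^2/2 - |y-x|^2)$ is uniformly convex in $B_{\rho}(x)$. It lies above $u$ at $x$ and below $u$ on $\partial B_{\rho}(x)$. Let $O = \{u < \tilde{\varphi}\} \cap B_{\rho}(x)$. Lowering the tangent planes of $\tilde{\varphi}$ shows that $\nabla\tilde{\varphi}(O) \subset \partial u(O)$, so
$$\int_O\det D^2\tilde{\varphi} \leq \int_OF\chi_{\Omega_1}.$$
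Divide by $|O|$, and let $\rho \to 0$ and then $\eps \to 0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Directions}]
Cover $\partial\Omega_1$ by finitely many balls $B_{\delta/8}(x_0)$ with $x_0 \in \partial\Omega_1$. For each of them take a cutoff that equals $1$ in $B_{\delta/4}(x_0)$ and is supported in $B_{\delta/2}(x_0)$. Pair it with $n$ fixed independent unit vectors in the cone $\{z_n > |z'|/\delta\}$, in the coordinates in which $\Omega_1$ lies above a graph. Next, with $d = \dist(\cdot,\,\partial\Omega_1)$, take a cutoff that equals $1$ in $\{d \geq \delta/32\}$ and vanishes in $\{d \leq \delta/64\}$, and pair it with the $n$ coordinate directions. For $r$ small, (a) is clear. Property (b) follows by treating the cases $d(x) \leq \delta/16$ and $d(x) > \delta/16$ separately.
\end{proof}

\begin{proof}[Proof of Lemma \ref{AllDirections}]
Let $h = |z|/r = C_1|z|/2$ and $i \in J(x)$. Then $y - he_i \in B_{\rho}(x)$. For $q' \in \partial u(y - he_i)$, the function $u - \ell_{q'}$ is nonnegative and vanishes at $y - he_i$, so
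$$u(y + he_i) + u(y - he_i) - 2u(y) \leq (u - \ell_{q'})(y + he_i) \leq m(2h).$$
Since $u - \ell_q$ is nonnegative and vanishes at $y$, it is at most $m(2h)$ at all the points $y \pm he_i$. Their convex hull contains $y + z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Matrix}]
The forms $\hat{A}_i$ are invariant under translations along $e$. After a shear of determinant one that fixes $e$, we may therefore assume that $H = e^{\perp}$. The restriction of $\hat{A}_i$ to $e^{\perp}$ is a Schur complement, and its determinant is $\det A_i/A_i[e]$. The result follows from the monotonicity and the log-concavity of the determinant on positive matrices.
\end{proof}

We finish with the two counterexamples announced in the introduction.

\begin{prop}\label{NoDini}
There are a bounded Lipschitz domain $\Omega_1 \subset \R^2$, a bounded convex domain $\Omega_2$, a positive density $f \in C\left(\overline{\Omega_1}\right)$ and a constant density $g$ such that $u \notin C^{1,\,1/2}\left(\overline{\Omega_1}\right)$.
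\end{prop}

\begin{proof}
Let $a(\varrho) = 1/|\log\varrho|$ for small $\varrho > 0$, so that $\varrho a' = a^2$ and $\varrho^2a'' = O(a^2)$. For small $x_1$ and $\tau,\,t \geq 0$ define
$$G(x_1,\,\tau) = a(x_1^2+\tau)\left(\frac{\tau}{3} - x_1^2\right), \qquad X = G + 2\tau G_{\tau}, \qquad W(x_1,\,t) = t\,G(x_1,\,t^2).$$
With $\tau = t^2$ we have $W_t = X$, $W_{tt} = 2tX_{\tau}$ and $W_{11} = tG_{11}$. As $x_1^2 + \tau \to 0$,
$$X_{\tau} = (1+o(1))\,a, \qquad G_{11} = -2(1+o(1))\,a.$$
So for small $c_1$ and $c_2$, the function $W$ is concave in $x_1$ and convex in $t$ on $[-c_1,\,c_1] \times [0,\,c_2]$. Hence
$$u(x_1,\,x_2) = \max_{0 \leq t \leq c_2}\left(tx_2 - W(x_1,\,t)\right)$$
is convex in $\{|x_1| < c_1\}$. Consider the Lipschitz domain
$$\Omega_1 = \{|x_1| < c_1,\ X(x_1,\,0) < x_2 < X(x_1,\,c_2^2)\}.$$
At the point $(x_1,\,X(x_1,\,t^2)) \in \Omega_1$ we have
$$\nabla u = (-W_1,\,t), \qquad \det D^2u = -\frac{W_{11}}{W_{tt}} = -\frac{G_{11}}{2X_{\tau}}.$$
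Thus $\det D^2u$ extends to a positive continuous function on $\overline{\Omega_1}$, and $\nabla u$ is a diffeomorphism onto
$$\Omega_2 = \{(y_1,\,t) : 0 < t < c_2,\ |y_1| < -W_1(c_1,\,t)\}.$$
Since $X_{\tau}(x_1,\,0) = a(x_1^2) - 3a(x_1^2)^2$, we have $X_{\tau 1}(c_1,\,0) > 0$ for $c_1$ small. If we then choose $c_2$ small, we get $-W_{1tt}(c_1,\,t) = -2tX_{\tau 1}(c_1,\,t^2) < 0$ for $0 < t < c_2$, so $\Omega_2$ is convex. Therefore $\nabla u$ is the optimal map from $f = \det D^2u/|\Omega_2|$ to the uniform density on $\Omega_2$. On the vertical axis we have $u_2 = t$ at $x_2 = (1+o(1))\,t^2a(t^2)$, so $u_2/\sqrt{x_2} \to \infty$ as $x_2 \to 0$.
\end{proof}

\begin{rem}
No $C^{1,\,\alpha}$ estimate is independent of the Lipschitz character of $\Omega_1$, even for smooth planar domains and constant densities. Given $\alpha > 0$, Wang \cite{W} constructed a strictly convex $C^1$ function $w$ in the plane, with $\det D^2w$ bounded between positive constants, which is not $C^{1,\,\alpha}$ near the origin. Let $\Omega_2$ be a small disk centered at $\nabla w(0)$, and let $\Omega = (\nabla w)^{-1}(\Omega_2)$. Then $\nabla w$ is the optimal map from the density $\chi_{\Omega}\det D^2w/|\Omega_2|$ to the uniform one on $\Omega_2$. This density is a weak limit of uniform densities on smooth domains obtained by finely perforating $\Omega$. The corresponding potentials converge uniformly to $w$ in $\Omega$ up to a constant, so their $C^{1,\,\alpha}$ norms are unbounded.
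\end{rem}

\end{document}
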